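\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Tb}{\mathrm{T}_1}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Cstar}{\mathrm{C}^*}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Sums of commutators in $\ZZ$-stable $\Cstar$-algebras}
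\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every element of a $\ZZ$-stable $\Cstar$-algebra that is annihilated by the bounded traces is a sum of three commutators, and of two if the algebra is unital, with a universal bound on the norms. Neither exactness nor the linearity of quasitraces is assumed.
\end{abstract}

\maketitle

\section{Introduction}

The elements of a $\Cstar$-algebra on which all bounded traces vanish are the norm limits of sums of commutators \cite{CP}. Whether a finite sum suffices, and with what control on its length and on the norms of its terms, has been studied by Fack \cite{Fack}, Thomsen \cite{Thomsen}, Pop \cite{Pop} and Marcoux \cite{Marcoux}, among others. Some hypothesis is needed, even for simple nuclear $\Cstar$-algebras \cite{PP,Rob15}. Ozawa \cite{Oza13} obtained uniform approximations by sums of commutators in exact $\Cstar$-algebras that absorb the Jiang--Su algebra $\ZZ$, and used them to describe the traces of ultraproducts. Ng and Robert \cite{NR} then showed that seven commutators suffice, and three in the unital case, in any pure $\Cstar$-algebra whose 2-quasitraces are traces. Every $\ZZ$-stable $\Cstar$-algebra is pure, and the condition on quasitraces holds for exact $\Cstar$-algebras \cite{Haa14}.

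When these results were proved, it was conceivable that every 2-quasitrace is a trace. This is now known to be false \cite{OpenAI,BR}, and it fails for $\ZZ$-stable algebras as natural as $\Cstar(\mathbb F_\infty)\otimes\ZZ$ (Example \ref{example}). The method of \cite{NR} cannot be extended to such algebras. It rests on strict comparison by traces, and this property itself forces quasitraces to be traces \cite[Theorem 3.6]{NR}. We show that the conclusion nevertheless holds for all $\ZZ$-stable $\Cstar$-algebras.

We use the notation of \cite{NR}. Thus $[x,y]=xy-yx$, the linear span of the commutators of $A$ is $[A,A]$, and $\Tb(A)$ is the set of positive tracial functionals on $A$ of norm at most one. We write $h\sim_{\Tr}0$ if $h\in\overline{[A,A]}$; equivalently, $\tau(h)=0$ for all $\tau\in\Tb(A)$. We call $A$ $\ZZ$-stable if $A\cong A\otimes\ZZ$. Separability is never assumed.

\begin{theorem}\label{main}
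There is a universal constant $C$ with the following property. If $A$ is a $\ZZ$-stable $\Cstar$-algebra and $h\in\overline{[A,A]}$, then
\[
h=[x_1,y_1]+[x_2,y_2]+[x_3,y_3]
\]
for some $x_i,y_i\in A$ with $\|x_i\|\cdot\|y_i\|\leq C\|h\|$. If $A$ is unital, the third commutator can be omitted.
\end{theorem}

In particular, $[A,A]$ is closed in every $\ZZ$-stable $\Cstar$-algebra. As a first application, exactness can be removed from Ozawa's theorem on traces of products \cite[Theorem 8]{Oza13}.

\begin{theorem}\label{mainproducts}
Let $A_1,A_2,\dots$ be $\ZZ$-stable $\Cstar$-algebras.
\begin{enumerate}[(i)]
\item The convex hull of $\bigcup_n\Tb(A_n)$ is weak* dense in $\Tb(\prod_nA_n)$.
\item For every free ultrafilter $U$ on $\N$, the traces $(a_n)_n\mapsto\lim_U\tau_n(a_n)$, with $\tau_n\in\Tb(A_n)$, are weak* dense in $\Tb(\prod_UA_n)$.
\end{enumerate}
\end{theorem}

A second application identifies the kernel of the de la Harpe--Skandalis determinant with the commutator subgroup in every unital $\ZZ$-stable $\Cstar$-algebra (Theorem \ref{determinant}).

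Single commutators behave differently. A traceless matrix is one commutator with a norm bound independent of its size \cite{SWZ,Tran}, and the analogous statement holds in finite von Neumann algebras \cite{Wang}. Cui and Ma \cite{CM} have obtained single commutators in a class of simple $\Cstar$-algebras of real rank zero. We show that a single commutator with a norm bound is possible only if all normalized quasitraces are traces (Theorem \ref{single}). So the number two in Theorem \ref{main} is optimal for each unital $\ZZ$-stable algebra with a nonlinear normalized quasitrace.

In place of comparison by traces we use the following result, which holds over any $\Cstar$-algebra.

\begin{theorem}\label{mainmatrix}
There exist a constant $C_0\geq1$ and, for each $n\in\N$, unitaries $u_1,u_2\in M_n(\C)$ with the following property. If $A$ is a $\Cstar$-algebra and $X\in M_n(A)$ satisfies $\sum_{i=1}^nX_{ii}=0$, then
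\[
X=[u_1,Y_1]+[u_2,Y_2]
\]
for some $Y_1,Y_2\in M_n(A)$ of norm at most $C_0\|X\|$.
\end{theorem}

The point is that $C_0$ does not depend on $n$; the corresponding bound in \cite[Theorem 2.7]{NR} is of order $n^3$. A trace zero element is always close to an average of many commutators of controlled norm. Theorem \ref{mainmatrix} exchanges the length of this average for the size of a matrix algebra, and $\ZZ$-stability absorbs the matrix algebra.

For $A=\C$, Theorem \ref{mainmatrix} is dual to a trace norm inequality of Tran \cite[Section 1]{Tran}, who derived it from Hastings's quantum expanders and the Mazur map. Our proof has the same outline, with the standard form of $M_n(A)^{**}$ in place of the Hilbert--Schmidt matrices. The transfer of a spectral gap from $L^2$ to noncommutative $L^1$ by taking square roots occurs earlier in \cite{Oza04}, and the use of expanders to replace one long linear relation by many short ones goes back to Kalton and Roberts \cite{KR}.

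Theorem \ref{main} does not contain \cite[Theorem 1.1]{NR}, since a pure $\Cstar$-algebra need not be $\ZZ$-stable. We have not been able to decide whether the hypothesis on quasitraces can be dropped for all pure $\Cstar$-algebras.

The paper is arranged as follows. In Section \ref{matrices} we prove Theorem \ref{mainmatrix} and apply it to $h\otimes1_n$. Section \ref{proofofmain} contains the proof of Theorem \ref{main}, and Section \ref{products} that of Theorem \ref{mainproducts}. Section \ref{quasitraces} deals with single commutators, and Section \ref{det} with the determinant.

\section{Commutators in matrix algebras}\label{matrices}

Let $A$ be a $\Cstar$-algebra and $M(A)$ its multiplier algebra. For $m\in\N$ and $r\geq0$ put
\[
\CC_m(A;r)=\Big\{\sum_{i=1}^m[x_i,y_i] : x_i,y_i\in A,\ \|x_i\|\cdot\|y_i\|\leq r\Big\}.
\]
After rescaling, we may always take $\|x_i\|,\|y_i\|\leq r^{1/2}$.

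Let $c\in A$ have polar decomposition $c=w|c|$ in $A^{**}$. The element $c^\flat=w|c|^{1/2}$ belongs to $\Cstar(c)$, and
\begin{equation}\label{factor}
c=c^\flat|c|^{1/2}=|c^*|^{1/2}c^\flat,
\end{equation}
where every factor has norm $\|c\|^{1/2}$. The identity $[v,c_1c_2]=[vc_1,c_2]+[c_2v,c_1]$ then gives
\begin{equation}\label{multiplier}
[v,c]\in\CC_2(A;\|v\|\cdot\|c\|)\qquad(v\in M(A),\ c\in A).
\end{equation}

We now choose the unitaries of Theorem \ref{mainmatrix}. There is a constant $\kappa\geq1$ such that, for each $n$, some unitaries $u_1,u_2\in M_n(\C)$ satisfy
\begin{equation}\label{gap}
\|z-\tr(z)1\|_2^2\leq\kappa\sum_{j=1}^2\|u_jzu_j^*-z\|_2^2\qquad(z\in M_n(\C)).
\end{equation}
Here $\tr$ is the normalized trace and $\|\cdot\|_2$ the associated norm. Indeed, Hastings \cite{Hastings} showed that for independent Haar unitaries $u_1,u_2$ the second largest eigenvalue of $z\mapsto\frac14\sum_j(u_jzu_j^*+u_j^*zu_j)$ tends in probability to $\sqrt3/2$. This gives \eqref{gap} for large $n$. For the finitely many remaining $n$ we take any pair that generates $M_n(\C)$ and enlarge $\kappa$. We fix these unitaries from now on.

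We need a familiar continuity property of the Jordan decomposition.

\begin{lemma}\label{jordan}
Let $\phi,\psi$ be hermitian functionals of norm at most $1$ on a $\Cstar$-algebra, with $\|\phi-\psi\|\leq\delta\leq1$. Then $\|\phi_\pm-\psi_\pm\|\leq4\delta^{1/2}$.
\end{lemma}

\begin{proof}
Let $p$ be the support projection of $\phi_+$ in the bidual. Then
\[
\|\psi\|-\delta\leq\|\phi\|=\phi(2p-1)\leq\psi(2p-1)+\delta=\|\psi\|-2\psi_+(1-p)-2\psi_-(p)+\delta,
\]
so $\psi_+(1-p)+\psi_-(p)\leq\delta$. Let $x$ be a contraction. By the Cauchy--Schwarz inequality, $|\psi_+(x)-\psi_+(pxp)|\leq2\delta^{1/2}$. Since $\phi_+(x)=\phi(pxp)$, we also have
\[
|\psi_+(pxp)-\phi_+(x)|\leq|(\psi-\phi)(pxp)|+|\psi_-(pxp)|\leq2\delta.
\]
This proves the estimate for the positive parts. For the negative parts, change signs.
\end{proof}

Regard the unitary group $\mathrm U(n)$ of $M_n(\C)$ as a subset of $M(M_n(A))$. For $u\in\mathrm U(n)$ and $\phi\in M_n(A)^*$, define $(u\cdot\phi)(X)=\phi(u^*Xu)$. Let
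\[
E(X)=\int_{\mathrm U(n)}u^*Xu\,du=\Big(\frac1n\sum_{i=1}^nX_{ii}\Big)\otimes1_n .
\]

\begin{proposition}\label{poincare}
Let $K=2^{18}\kappa^2$. Every hermitian $\phi\in M_n(A)^*$ satisfies
\[
\|\phi-\phi\circ E\|\leq K\max_{j=1,2}\|u_j\cdot\phi-\phi\|.
\]
\end{proposition}

\begin{proof}
Let $(N,H,J,P)$ be the standard form of $N=M_n(A)^{**}$. By \cite[Lemma 2.10]{Haa75}, each positive $\omega\in M_n(A)^*$ is the vector functional of a unique $\xi_\omega\in P$, and
\begin{equation}\label{PS}
\|\xi_\omega-\xi_{\omega'}\|^2\leq\|\omega-\omega'\|\leq\|\xi_\omega-\xi_{\omega'}\|\cdot\|\xi_\omega+\xi_{\omega'}\|.
\end{equation}
The unitary $\pi(u)=uJuJ$ preserves $P$, so $\pi(u)\xi_\omega=\xi_{u\cdot\omega}$ for $u\in\mathrm U(n)$.

The maps $z\mapsto z$ and $z\mapsto Jz^*J$ make $H$ into a unital bimodule over $M_n(\C)$. Every such bimodule is a multiple of $L^2(M_n(\C),\tr)$. Hence $\pi$ is a multiple of the conjugation representation of $\mathrm U(n)$. If $Q$ denotes the projection onto the $\pi$-invariant vectors, then \eqref{gap} gives
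\[
\|\xi-Q\xi\|^2\leq\kappa\sum_{j=1}^2\|\pi(u_j)\xi-\xi\|^2\qquad(\xi\in H).
\]
Suppose that $\omega\geq0$, $\|\omega\|\leq1$, and $\|u_j\cdot\omega-\omega\|\leq\gamma$ for $j=1,2$. By the first inequality in \eqref{PS}, $\|\xi_\omega-Q\xi_\omega\|^2\leq2\kappa\gamma$. Therefore $\|\pi(u)\xi_\omega-\xi_\omega\|\leq2(2\kappa\gamma)^{1/2}$ for every $u\in\mathrm U(n)$. Applying the second inequality in \eqref{PS} and integrating over $u$, we get
\begin{equation}\label{positive}
\|\omega\circ E-\omega\|\leq4(2\kappa\gamma)^{1/2}.
\end{equation}

Now let $\phi$ be hermitian. Both sides of the desired inequality are homogeneous, and both are unchanged if $\phi$ is replaced by $\phi-\phi\circ E$. So we may assume that $\phi\circ E=0$ and $\|\phi\|=1$. Put $\delta=\max_j\|u_j\cdot\phi-\phi\|$. If $\delta>1$ there is nothing to prove. Otherwise, since $(u_j\cdot\phi)_\pm=u_j\cdot\phi_\pm$, Lemma \ref{jordan} shows that \eqref{positive} applies to $\omega=\phi_\pm$ with $\gamma=4\delta^{1/2}$. Thus
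\[
1=\|\phi\circ E-\phi\|\leq8(8\kappa)^{1/2}\delta^{1/4},
\]
which says that $K\delta\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainmatrix}]
Consider the convex set
\[
S=\Big\{\sum_{j=1}^2(u_j^*Z_ju_j-Z_j) : Z_j\in M_n(A)\text{ selfadjoint},\ \|Z_j\|\leq K\Big\}\subseteq\ker E.
\]
Let $X$ be a selfadjoint contraction in $\ker E$. For every hermitian functional $\phi$, Proposition \ref{poincare} gives
\[
\phi(X)=(\phi-\phi\circ E)(X)\leq K\sum_{j=1}^2\|u_j\cdot\phi-\phi\|=\sup_{S}\phi.
\]
By the Hahn--Banach theorem, $X\in\overline S$. So $X$ differs from an element of $S$ by a selfadjoint element of $\ker E$ of norm at most $1/2$. Repeating the argument on the remainder and summing a geometric series, we obtain $X=\sum_j(u_j^*Z_ju_j-Z_j)$ with $\|Z_j\|\leq2K$. Finally, $u_j^*Z_ju_j-Z_j=[u_j,-u_j^*Z_j]$. Treating real and imaginary parts separately, we obtain the theorem with $C_0=4K$.
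\end{proof}

The next lemma is a form of the theorem of Cuntz and Pedersen \cite{CP}.

\begin{lemma}\label{convexhull}
Let $h\in A$ be a contraction with $h\sim_{\Tr}0$. Then $h$ lies in the closed convex hull of $\CC_1(A;3)$.
\end{lemma}

\begin{proof}
The set $\CC_1(A;1)$ is balanced. So it suffices to show that $|\phi(h)|\leq3$ whenever $\phi\in A^*$ and $|\phi|\leq1$ on $\CC_1(A;1)$. Extend $\phi$ normally to $M=A^{**}$. By Kaplansky's density theorem and the separate weak* continuity of multiplication, $|\phi|\leq1$ on $\CC_1(M;1)$.

By Dixmier's approximation theorem, the closed convex hull of the unitary orbit of $h$ in $M$ contains a central element $z$. Since $uhu^*-h=[u,hu^*]$, we have $|\phi(z-h)|\leq1$. Let $e$ be the central projection such that $eM$ is finite and $(1-e)M$ is properly infinite. Then $ez$ is the center-valued trace of $eh$, which is $0$ because $h\in\overline{[A,A]}$. Choose $s_1,s_2\in M$ with $s_1^*s_1=s_2^*s_2=s_1s_1^*+s_2s_2^*=1-e$. Then $z=[s_1^*,zs_1]+[s_2^*,zs_2]$, and so $|\phi(z)|\leq2$.
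\end{proof}

\begin{theorem}\label{stable}
Let $C_1=12C_0$. Let $A$ be any $\Cstar$-algebra, $h\in\overline{[A,A]}$ and $\epsilon>0$. For all sufficiently large $n$, the element $h\otimes1_n$ is within $\epsilon$ of $\CC_5(M_n(A);C_1\|h\|)$.
\end{theorem}

\begin{proof}
We may assume that $\|h\|=1$. Apply Lemma \ref{convexhull} and approximate the coefficients of a convex combination by multiples of $1/n$. For all large $n$ we obtain $c_1,\dots,c_n\in\CC_1(A;3)$ whose average $h'$ satisfies $\|h-h'\|<\epsilon$. The matrix $D=\diag(c_1,\dots,c_n)$ belongs to $\CC_1(M_n(A);3)$. The matrix $h'\otimes1_n-D$ has norm at most $12$, and its diagonal entries add up to $0$. By Theorem \ref{mainmatrix} and \eqref{multiplier}, it belongs to $\CC_4(M_n(A);12C_0)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofofmain}

The proof has three steps: approximation by ten commutators, an exact sum of forty-five, and the reduction to three or two. We begin with the facts about $\ZZ$ that will be used. Let
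\[
\ZZ_{n,n+1}=\{f\in C([0,1],M_n\otimes M_{n+1}) : f(0)\in M_n\otimes1,\ f(1)\in1\otimes M_{n+1}\}.
\]
\begin{enumerate}[(Z1)]
\item The algebra $\ZZ$ is simple, unital and nuclear, and has a unique tracial state $\tau$. Moreover, $\ZZ\otimes\ZZ\cong\ZZ$ and the unital endomorphisms of $\ZZ$ are approximately inner \cite{JS}.
\item For each $n$ there is a unital embedding $\ZZ_{n,n+1}\subseteq\ZZ$ such that $\tau(f)=\int_0^1\tr(f(t))\,dt$ \cite[Theorem 2.1]{Ror04}.
\item Let $d_\tau(a)=\lim_k\tau(a^{1/k})$. If $a,b\in\ZZ_+$ and $d_\tau(a)<d_\tau(b)$, then $a$ is Cuntz subequivalent to $b$ \cite[Corollary 4.6]{Ror04}. Hence, for each $\epsilon>0$, there is $r\in\ZZ$ such that $r^*r=(a-\epsilon)_+$ and $rr^*\in\her(b)$ \cite[Proposition 2.4]{Ror92}.
\end{enumerate}
Comparison will be used only inside $\ZZ$. We regard the elements of $\ZZ$ as multipliers of $A\otimes\ZZ$.

\begin{proposition}\label{approximate}
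If $A$ is $\ZZ$-stable and $h\in\overline{[A,A]}$, then $h$ lies in the closure of $\CC_{10}(A;C_1\|h\|)$.
\end{proposition}

\begin{proof}
Let $\epsilon>0$. Choose $n$ so that Theorem \ref{stable} applies to both $n$ and $n+1$. Thus $h\otimes1_n$ is within $\epsilon$ of a sum $\sum_{i=1}^5[X_i,Y_i]$ in $A\otimes M_n$, and $h\otimes1_{n+1}$ is within $\epsilon$ of a sum $\sum_{i=1}^5[X_i',Y_i']$ in $A\otimes M_{n+1}$, with the stated bounds. View all these matrices in $A\otimes M_n\otimes M_{n+1}$. The functions
\[
(1-t)^{1/2}X_i,\quad(1-t)^{1/2}Y_i,\quad t^{1/2}X_i',\quad t^{1/2}Y_i'
\]
belong to $A\otimes\ZZ_{n,n+1}\subseteq A\otimes\ZZ$. The sum of their ten commutators is within $\epsilon$ of $(1-t)h\otimes1+th\otimes1=h\otimes1$. So $h\otimes1$ lies in the closure of $\CC_{10}(A\otimes\ZZ;C_1\|h\|)$.

By (Z1), there are isomorphisms $\ZZ\otimes\ZZ\to\ZZ$ whose restrictions to the first factor converge pointwise to the identity. Since $A\cong A\otimes\ZZ$, these induce isomorphisms $\theta_k\colon A\otimes\ZZ\to A$ such that $\theta_k(a\otimes1)\to a$ for all $a\in A$. Applying the $\theta_k$ finishes the proof.
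\end{proof}

For the rest of this section we put $n=45$ and fix an embedding $\ZZ_{n,n+1}\subseteq\ZZ$ as in (Z2). Identifying $C[0,1]$ with the center of $\ZZ_{n,n+1}$, we have $C[0,1]\subseteq\ZZ$, and $\tau$ restricts to Lebesgue measure. For a relatively open set $U\subseteq[0,1]$, let $\ZZ_U$ be the hereditary subalgebra of $\ZZ$ generated by $C_0(U)$.

\begin{lemma}\label{isometry}
Let $g\in C[0,1]_+$ and $b\in\ZZ_+$. If the closed support of $g$ has measure less than $d_\tau(b)$, then there is $v\in\ZZ$ such that $v^*v=g$ and $vv^*\in\her(b)$.
\end{lemma}

\begin{proof}
Choose a positive contraction $g'\in C[0,1]$ with $g'g=g$ and $d_\tau(g')<d_\tau(b)$. By (Z3), there is $r$ with $r^*r=(g'-\frac12)_+$ and $rr^*\in\her(b)$. Take $v=\sqrt2\,rg^{1/2}$.
\end{proof}

The following lemma is a variant of \cite[Lemma 2.8]{NR} that keeps track of the subalgebra in which an element has trace zero.

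\begin{lemma}\label{move}
Let $A$ be a $\Cstar$-algebra, and let $F_0,F$ be nonzero hereditary subalgebras of $\ZZ$.
\begin{enumerate}[(i)]
\item Let $v_1,\dots,v_m\in\ZZ$ be contractions such that $v_lv_l^*\in F$ and $\sum_lv_l^*v_l$ acts as a unit on $F_0$. Let $c\sim_{\Tr}0$ in $A\otimes F_0$, and write $c=c_1c_2$ as in \eqref{factor}. Then
\[
c=\sum_{l=1}^m[c_1v_l^*,v_lc_2]+c',
\]
where $c'\in A\otimes F$, $\|c'\|\leq m\|c\|$, and $c'\sim_{\Tr}0$ in $A\otimes F$.
\item If $c\in A\otimes F$ and $c\sim_{\Tr}0$ in $A\otimes\ZZ$, then $c\sim_{\Tr}0$ in $A\otimes F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Define $\Theta\colon A\otimes F_0\to A\otimes F$ by $\Theta(x)=\sum_lv_lxv_l^*$. The stated identity holds with $c'=\Theta(c_2c_1)$. We have
\[
\Theta([x,y])=\sum_{k,l}[v_lxv_k^*,v_kyv_l^*]\qquad(x,y\in A\otimes F_0),
\]
so $\Theta$ preserves trace zero elements. Since $c_2c_1\sim_{\Tr}0$ in $A\otimes F_0$, the claim follows.

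(ii) Since $\ZZ$ is simple and unital, there are $v_l$ with $v_lv_l^*\in F$ and $\sum_lv_l^*v_l=1$. Apply (i) with $F_0=\ZZ$. Now $c_1,c_2\in\Cstar(c)\subseteq A\otimes F$, so the elements $c_1v_l^*$ and $v_lc_2$ also belong to $A\otimes F$.
\end{proof}

To remove the approximation we use the technique of Fack \cite{Fack}, in the form given to it in \cite[Theorem 2.9]{NR}.

\begin{proposition}\label{exact}
If $A$ is $\ZZ$-stable and $h\in\overline{[A,A]}$, then $h\in\CC_{45}(A;C_1\|h\|)$.
\end{proposition}

\begin{proof}
It suffices to prove the statement for $A\otimes\ZZ$, with $\|h\|=1$. Note that $A\otimes F$ is $\ZZ$-stable for every subalgebra $F\subseteq\ZZ$, because $A$ is.

Let $U_0=W_0=[0,1]$. For $j\geq1$, let $U_j=(2^{-j},2^{-j+1})$ and let $W_j$ be its open middle half. For $j\geq0$, choose $g_j\in C_0(U_j)$ with $0\leq g_j\leq1$ and $g_j=1$ on $W_j$. Since $|W_{j+1}|=|U_j|/4$, we can write $g_j$ as a sum of five positive functions whose closed supports have measure less than $|W_{j+1}|$. Lemma \ref{isometry} gives contractions $v_{j,1},\dots,v_{j,5}$ such that
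\[
\sum_{l=1}^5v_{j,l}^*v_{j,l}=g_j,\qquad v_{j,l}v_{j,l}^*\in\ZZ_{W_{j+1}}.
\]
Put $B_j=A\otimes\ZZ_{W_j}$ and $D_j=A\otimes\ZZ_{U_j\cup U_{j+1}}$. Observe that $v_{j,l}\in\ZZ_{U_j\cup U_{j+1}}$.

We construct $h_j\in B_j$ with $\|h_j\|\leq4^{-j}$ and $h_j\sim_{\Tr}0$ in $B_j$, starting from $h_0=h$. Given $h_j$, Proposition \ref{approximate} yields $r_j\in B_j$ such that
\[
h_j-r_j\in\CC_{10}(B_j;4^{-j}C_1),\qquad\|r_j\|\leq4^{-j}/20.
\]
Then $r_j\sim_{\Tr}0$ in $B_j$. By Lemma \ref{move}(i), there is $h_{j+1}\in B_{j+1}$, of trace zero in $B_{j+1}$, such that $\|h_{j+1}\|\leq5\|r_j\|\leq4^{-j-1}$ and $r_j-h_{j+1}\in\CC_5(D_j;4^{-j})$. Consequently,
\[
h=\sum_{j=0}^\infty(h_j-h_{j+1})=\sum_{j=0}^\infty\sum_{i=1}^{15}[x_{j,i},y_{j,i}],
\]
where $x_{j,i},y_{j,i}\in D_j$ have norm at most $2^{-j}C_1^{1/2}$.

The algebras $D_1,D_3,\dots$ are pairwise orthogonal. So, for each $i$,
\[
\sum_{j\text{ odd}}[x_{j,i},y_{j,i}]=\Big[\sum_{j\text{ odd}}x_{j,i},\sum_{j\text{ odd}}y_{j,i}\Big],
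\]
and both entries on the right have norm at most $C_1^{1/2}$. The same applies to $D_2,D_4,\dots$. Together with the terms for which $j=0$, this gives $45$ commutators.
\end{proof}

The last step uses the bidiagonal matrices of \cite[Lemma 2.5]{NR} and Rosenblum's equation, as in \cite{Marcoux}. A first commutator moves $h$ into a matrix subalgebra, much as in \cite[Lemma 4.8]{NR}. We arrange for the same commutator to adjust the diagonal.

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to treat $B=A\otimes\ZZ$, with $h\sim_{\Tr}0$ and $\|h\|=1$. Below, ``bounded'' means bounded by a universal constant. Recall that $n=45$.

\emph{Step 1: a matrix subalgebra.} Let $\eta=1/(15n)$ and $U=[0,1-\eta)$. Choose $f\in C[0,1]$ with $0\leq f\leq1$, $f=1$ on $U$, and $f(1)=0$. Put $E_{kl}=f\cdot(e_{kl}\otimes1)\in\ZZ_{n,n+1}$, where the $e_{kl}$ are the matrix units of $M_n$. The $E_{kl}$ commute with $C[0,1]$. They act on $\ZZ_U$ as matrix units whose diagonal sum is the identity. Therefore
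\[
G:=A\otimes\ZZ_U\cong M_n(D),\quad\text{where }D=A\otimes F\text{ and }F=E_{11}\ZZ_UE_{11}.
\]
Here $F$ is hereditary in $\ZZ$, and $D$ is $\ZZ$-stable.

Choose $g\in C_0(U)$ with $0\leq g\leq1$ and $g=1$ on $[0,1-3\eta]$. Choose $\chi\in C[0,1]$ with $0\leq\chi\leq1$, equal to $1$ on $[1-3\eta,1]$, and supported in $[1-4\eta,1]$. Then $\chi(1-g)=1-g$. Multiplying $E_{11}$ by positive functions with open supports $(0,\frac13)$ and $(\frac13,\frac23)$, we get two orthogonal positive elements of $F$ on which $d_\tau$ equals $1/(3n)>4\eta$. By Lemma \ref{isometry}, there are $v_1,v_2\in\ZZ$ such that
\[
v_1^*v_1=v_2^*v_2=\chi,\qquad v_1^*v_2=0,\qquad v_1v_1^*,\ v_2v_2^*\in F.
\]

\emph{Step 2: moving $h$ into $G$.} Write $h=ghg+p_1+p_2$, where $p_1=(1-g)h$ and $p_2=gh(1-g)$. Define contractions $r_1=|p_1^*|^{1/2}$ and $r_2=|p_2|^{1/2}$. Then $\chi$ acts as a unit on $r_1$ and $r_2$. Moreover, $p_1=r_1p_1^\flat$ and $p_2=p_2^\flat r_2$ by \eqref{factor}. Put
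\[
\alpha_0=r_1v_1^*+p_2^\flat v_2^*,\qquad\beta_0=v_1p_1^\flat+v_2r_2.
\]
These are elements of $B$ of norm at most $2$. They satisfy
\[
\alpha_0\beta_0=p_1+p_2,\qquad\beta_0\alpha_0\in D,\qquad\alpha_0E_{11}=\alpha_0,\qquad E_{11}\beta_0=\beta_0.
\]
Hence $H=h-[\alpha_0,\beta_0]=ghg+\beta_0\alpha_0$ is a bounded element of $G=M_n(D)$.

\emph{Step 3: adjusting the diagonal.} Let $\sigma=\sum_kH_{kk}\in D$. In $M_n(D)$, a matrix is congruent modulo commutators to the sum of its diagonal entries placed in the first corner. So $\sigma\sim_{\Tr}0$ in $B$, and hence in $D$, by Lemma \ref{move}(ii). By Proposition \ref{exact},
\[
\sigma=\sum_{k=1}^n[a_k,b_k]
\]
with $a_k,b_k\in D$. We scale these so that $\|a_k\|\leq\frac14$ and the $b_k$ are bounded. Put $d_k=H_{kk}-[a_k,b_k]$ and $s_k=d_1+\dots+d_k$, so that $s_n=0$. Factor $s_k=q_kt_k$ in $D$ as in \eqref{factor}, and define
\[
\alpha_1=\sum_{k=1}^{n-1}(q_k\otimes e_{k,k+1}+t_k\otimes e_{k+1,k+1}),\qquad
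\beta_1=\sum_{k=1}^{n-1}(t_k\otimes e_{k+1,k}+q_k\otimes e_{k+1,k+1}).
\]
With the convention $q_0=t_0=q_n=t_n=0$, the $k$-th diagonal entry of $[\alpha_1,\beta_1]$ is
\[
(q_kt_k+t_{k-1}q_{k-1})-(t_{k-1}q_{k-1}+q_{k-1}t_{k-1})=d_k.
\]

The first column of $\alpha_1$ and the first row of $\beta_1$ vanish. Therefore $\alpha_0\beta_1=\alpha_1\beta_0=0$, and
\[
H':=h-[\alpha_0+\alpha_1,\beta_0+\beta_1]=H-[\alpha_1,\beta_1]+\beta_0\alpha_1+\beta_1\alpha_0.
\]
The element $\beta_0\alpha_1$ belongs to $G$, is supported in the first row, and has zero first column. So its diagonal is zero. Similarly, $\beta_1\alpha_0$ belongs to $G$ and has zero diagonal. Thus $H'$ is a bounded element of $M_n(D)$ with $H'_{kk}=[a_k,b_k]$ for all $k$.

\emph{Step 4: the remaining commutator.} For $k\neq l$, the map $y\mapsto(k-l)y+a_ky-ya_l$ is invertible on $D$, and its inverse has norm at most $2$. Let $Y_{kl}$ be the preimage of $H'_{kl}$, and let $Y_{kk}=b_k$. Then $Y=(Y_{kl})$ is a bounded element of $G$, and
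\[
H'=[X,Y],\quad\text{where }X=\sum_{k=1}^nkE_{kk}+\diag(a_1,\dots,a_n)\in M(B).
\]
The element $X$ is bounded too. If $A$ is unital, then $X\in B$, and $h=[\alpha_0+\alpha_1,\beta_0+\beta_1]+[X,Y]$ is a sum of two commutators. In general, \eqref{multiplier} expresses $[X,Y]$ as a sum of two commutators of bounded elements of $B$.
\end{proof}

\section{Traces of products}\label{products}

The passage from commutator bounds to traces of products is due to Ozawa; see \cite[Theorem 8]{Oza13} and \cite[Proposition 2.3]{NR}. We include the argument, since it is short.

\begin{proof}[Proof of Theorem \ref{mainproducts}]
Let $h=(h_n)_n$ be a selfadjoint contraction in $\prod_nA_n$, and put $r_n=\sup\{\tau(h_n):\tau\in\Tb(A_n)\}\in[0,1]$. The two sets that are claimed to be dense are convex. Their suprema at $h$ are $\sup_nr_n$ and $\lim_Ur_n$, respectively. By the Hahn--Banach theorem, it suffices to show that $\tau(h)\leq\sup_nr_n$ for all $\tau\in\Tb(\prod_nA_n)$, and that $\tau(h)\leq\lim_Ur_n$ if $\tau$ factors through $\prod_UA_n$.

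Let $S_n$ be the set of selfadjoint $b\in A_n$ with $-1\leq b\leq r_n$. If $\phi\in A_n^*$ is hermitian and vanishes on $[A_n,A_n]$, then $\phi_+$ and $\phi_-$ are traces. Using Kaplansky's density theorem, we get
\[
\phi(h_n)\leq r_n\|\phi_+\|+\|\phi_-\|=\sup_{S_n}\phi.
\]
By the Hahn--Banach theorem again, given $\epsilon>0$ there are $b_n\in S_n$ and selfadjoint $c_n\in\overline{[A_n,A_n]}$ such that $\|h_n-b_n-c_n\|\leq\epsilon$. The sequence $(c_n)_n$ is bounded. By Theorem \ref{main}, it is a sum of three commutators in $\prod_nA_n$. Hence $\tau(h)\leq\tau((b_n)_n)+\epsilon$. Since $b_n\leq r_n$ and $\epsilon$ is arbitrary, both inequalities follow.
\end{proof}

\begin{corollary}\label{unique}
\begin{enumerate}[(i)]
\item If a unital $\ZZ$-stable $\Cstar$-algebra has a unique tracial state, then so does its ultrapower along any free ultrafilter on $\N$.
\item There is $m\in\N$ such that every unital $\ZZ$-stable $\Cstar$-algebra without tracial states contains elements $x_1,\dots,x_m$ with $\sum_ix_i^*x_i=1$ and $\sum_ix_ix_i^*\leq\frac12$.
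\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) is immediate from Theorem \ref{mainproducts}(ii). If (ii) fails, choose for each $m$ a counterexample $A_m$. By Theorem \ref{mainproducts}(i), $\prod_mA_m$ has no tracial state. By Haagerup's criterion \cite{Haa14} (see also \cite[Theorem 1.13]{BR}), it contains finitely many $x_i$ with $\sum_ix_i^*x_i=1$ and $\|\sum_ix_ix_i^*\|<1$. Replacing the $x_i$ by their products of a sufficiently large fixed length, we may assume that $\sum_ix_ix_i^*\leq\frac12$. The images of these elements in $A_m$ give a contradiction for large $m$.
\end{proof}

\section{Quasitraces and single commutators}\label{quasitraces}

In this section, quasitraces are normalized 2-quasitraces on unital $\Cstar$-algebras. Theorem \ref{main} shows that, for $\ZZ$-stable algebras, nonlinear quasitraces are no obstruction to norm-controlled sums of two commutators. They do obstruct a single commutator.

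\begin{theorem}\label{single}
Let $A$ be a unital $\Cstar$-algebra. Suppose that there is a constant $L$ such that $h\in\CC_1(A;L\|h\|)$ for every $h\in[A,A]$. Then every quasitrace on $A$ is a trace.
\end{theorem}

\begin{proof}
Suppose not. The quasitraces form a compact convex set, and the tracial states form a closed convex subset. So some extreme quasitrace $q$ is not a trace. Fix a free ultrafilter $U$, and let $R$ be the quotient of $\ell^\infty(A)$ by the ideal of sequences with $\lim_Uq(a_k^*a_k)=0$. By \cite{BH} and \cite[Section 4]{Haa14}, the image of $A$ in $R$ is contained in a finite $\mathrm{AW}^*$-factor $M\subseteq R$, whose unique quasitrace induces $q$ on $A$. A tracial state on $R$ would restrict to this quasitrace, and then $q$ would be a trace. So $R$ has no tracial state.

By Pop's theorem \cite{Pop}, the unit of $R$ is a finite sum of commutators. Lifting them, we get a bounded sequence $(h_k)_k$ in $[A,A]$ whose image in $R$ is $1$. By hypothesis, $h_k=[x_k,y_k]$ for some bounded sequences $(x_k)_k$ and $(y_k)_k$. Then the unit of $R$ is a commutator, contrary to the Wintner--Wielandt theorem.
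\end{proof}

\begin{example}\label{example}
By \cite{OpenAI} (see \cite[Theorem 2.1]{BR}), there is a separable unital $\Cstar$-algebra $B$ with a quasitrace and no tracial state. The quasitrace extends compatibly to the algebras $M_{2^k}(B)$, and hence to $B\otimes M_{2^\infty}$, which contains $B\otimes\ZZ$ unitally. So $B\otimes\ZZ$ has a quasitrace and no tracial state. By Theorem \ref{main}, each of its elements is a sum of two commutators with the universal norm bound.

Since $B$ is a quotient of the full group $\Cstar$-algebra $\Cstar(\mathbb F_\infty)$, the algebra $\Cstar(\mathbb F_\infty)\otimes\ZZ$ also has a quasitrace that is not a trace. Thus the results of \cite{Oza13} and \cite{NR} do not apply to it. By Theorems \ref{main} and \ref{single}, the least number of commutators that represent its trace zero elements with a uniform norm bound is exactly two.
\end{example}

\section{The determinant map}\label{det}

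Let $A$ be a unital $\Cstar$-algebra. Let $\mathrm U^0(A)$ be the identity component of its unitary group, and $\mathrm{DU}^0(A)$ the commutator subgroup of $\mathrm U^0(A)$, with no closure taken. The de la Harpe--Skandalis determinant \cite{HS} is a homomorphism $\Delta_{\Tr}$ from $\mathrm U^0(A)$ to the quotient of $A/\overline{[A,A]}$ by the image of $\mathrm K_0(A)$. It sends $\prod_ke^{2\pi ih_k}$ to the class of $\sum_kh_k$. Ng and Robert determined its kernel when $A=M_3(B)$, with $B$ unital and pure and the bounded 2-quasitraces of $B$ traces \cite[Theorem 6.1]{NR}. For $\ZZ$-stable algebras, neither the matrix structure nor the condition on quasitraces is needed.

\begin{theorem}\label{determinant}
If $A$ is a unital $\ZZ$-stable $\Cstar$-algebra, then the kernel of $\Delta_{\Tr}$ in $\mathrm U^0(A)$ is $\mathrm{DU}^0(A)$.
\end{theorem}

\begin{proof}
The kernel contains $\mathrm{DU}^0(A)$ because the range of $\Delta_{\Tr}$ is abelian. For the converse we use two known results, neither of which involves quasitraces.
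\begin{enumerate}[(a)]
\item If $A$ is unital and pure, and $u\in\mathrm U^0(A)$ satisfies $\Delta_{\Tr}(u)=0$, then $u\in\mathrm{DU}^0(A)\,e^{ih}$ for some selfadjoint $h\in\overline{[A,A]}$ \cite[Lemma 6.3]{NR}.
\item If $A$ is unital and $h\in[A,A]$ is selfadjoint, then $e^{ih}\in\mathrm{DU}^0(A)$ \cite[Section 6]{Rob19}.
\end{enumerate}
A $\ZZ$-stable algebra is pure \cite{Ror04}, so (a) applies. By Theorem \ref{main}, $\overline{[A,A]}=[A,A]$. Hence (b) applies to the element $h$ given by (a).
\end{proof}

\begin{remark}
Chand and Robert \cite[Theorem B]{CR} proved that the special unitary group $\mathrm{SU}_0(A)$ has the invariant automatic continuity property whenever $A$ is unital, has bounded commutators generation, and contains a full square zero element. Theorem \ref{main} gives bounded commutators generation for $\ZZ$-stable algebras, and any nonzero square zero element of $\ZZ$ is full in $A\otimes\ZZ$. Their theorem therefore applies to all unital $\ZZ$-stable $\Cstar$-algebras.
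\end{remark}

\end{document}
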